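\documentclass[reqno]{amsart}
\usepackage[marginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{hypothesis}{Hypothesis}
\renewcommand\thehypothesis{(H\arabic{hypothesis})}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ad}{ad}
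\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Cor}{Cor}

\title[Exponential mixing or an invariant foliation]{A positive Lyapunov exponent and diffusive noise imply exponential mixing or an invariant foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that smooth random diffeomorphisms with diffusive noise and a positive top Lyapunov exponent are quenched exponentially mixing on a connected attractor, unless they preserve a foliation or a finite web of foliations. The dimension is arbitrary, the maps may be dissipative, and other exponents may vanish. Without such a web the Lyapunov spectrum is also simple, apart from algebraic, contact and complex exceptions.
\end{abstract}
\maketitle

\section{Introduction}

A random dynamical system can lose memory in two ways. One may average over the noise, and ask whether the law of a single trajectory forgets its starting point. For diffusive noise this is a matter of Markov chain theory, and it happens even for random rotations. Or one may fix a typical realization of the noise, and ask whether a cloud of initial conditions is mixed by the resulting sequence of maps. This second, \emph{quenched}, property has to be produced by the dynamics.

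Chaos is usually diagnosed by one number, the top Lyapunov exponent $\lambda_1$. It is therefore a basic question whether $\lambda_1>0$ forces quenched exponential mixing. Some restriction is needed. Take the product of a hyperbolic automorphism of $\mathbb T^2$ and the identity of $\mathbb T^1$, and add noise to all three coordinates. Then $\lambda_1>0$, but the difference between the third coordinates of two trajectories never changes. The reason is that all the random maps preserve one and the same foliation.

Lamb, Tenaglia and Turaev \cite{LTT} showed that, for endomorphisms with diffusive noise, nonuniform expansion in all directions gives dense random horseshoes and a random Young tower with exponential tails. Exponential decay of correlations would follow if the tower were mixing, which they expect but leave open. Tenaglia \cite{Ten} has since treated an example with a contracting direction, the random standard map.

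The usual route to quenched mixing goes through the \emph{two-point motion}, that is, two trajectories driven by the same noise. It is due to Baxendale and Stroock \cite{BS} and to Dolgopyat, Kaloshin and Koralov \cite{DKK}, and it assumes that the noise is nondegenerate on pairs of points and on tangent directions. These assumptions are much stronger than diffusivity, and they are checked model by model; see, for instance, \cite{BBPS,BCG,LS,Ten}. For volume-preserving systems there is a second route, which also allows discrete noise. DeWitt and Dolgopyat proved exponential mixing on surfaces under expansion on average \cite{DD1}. In any dimension, under coexpansion on average, they proved an essential spectral gap, which gives exponential mixing once all iterates are known to be ergodic \cite{DD2}. Ergodicity has been obtained under gap conditions on the exponents \cite{DDZ,BEFR}.

In this paper we show that, for smooth random diffeomorphisms with diffusive noise, invariant foliations are the only obstruction. If $\lambda_1>0$ and no finite web of foliations is invariant, then the system is quenched exponentially mixing on its attractor, provided that the attractor is connected (Theorem \ref{thm1}). We assume no invariant volume, no hyperbolicity, and nothing about the two-point or projective motions. On some manifolds, such as even-dimensional spheres, there are no webs at all, and $\lambda_1>0$ is the only dynamical hypothesis left.

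Behind this lies a rigidity statement (Theorem \ref{thm2}). Either the system is a random walk on a compact quotient of a simple Lie group, or the noise is automatically nondegenerate on configurations of any number of points, up to a finite symmetry. The same analysis shows that, with three geometric exceptions, all Lyapunov exponents are distinct (Theorem \ref{thm3}). For products of random matrices, simplicity depends on the Zariski closure of the generators \cite{GR,GM}, and irreducibility does not suffice. Here it is nonlinearity that forces the relevant group to be large. We use invertibility and infinite differentiability throughout, so our results do not apply to the maps with critical points of \cite{LTT}.

The proof has two main steps. First, the jets of the vector fields along which the noise acts form a Lie algebra, although only forward compositions are allowed. In the absence of webs, this algebra is either finite-dimensional or large enough to move several points independently. For this we adapt ideas from Guillemin's theory of transitive Lie algebras \cite{Gui1,Gui2} and Goursat's lemma. This local information leaves finitely many ergodic components for the two-point motion. The second step shows that there is only one. It transplants to attractors the arguments on equal weights and stable pairs that were used to solve the road colouring problem \cite{Fri,CKK,Tra}. Pesin theory is not used, which is why zero exponents do no harm.

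Section \ref{s2} contains the hypotheses and the results. Section \ref{s3} studies the one-point motion and the vector fields of the noise, and Section \ref{s4} shows that nearby points repel each other. Section \ref{s5} analyses the Lie algebra. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{s6}, and Theorem \ref{thm3} and the corollaries in Section \ref{s7}.

\section{Hypotheses and main results}\label{s2}

\subsection{Hypotheses}
Let $M$ be a connected Riemannian manifold of dimension $d$, without boundary. The noise takes values in $A=W\times I$. Here $W$ is a connected Polish space with a Borel probability of full support, and $I\subset\R$ is an open interval with a positive continuous probability density. Let $\nu$ be the product measure on $A$. To each \emph{letter} $a=(b,t)\in A$ we associate a diffeomorphism $f_a$ of $M$. We shall only differentiate the noise in the scalar coordinate $t$.

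\begin{hypothesis}\label{H1}
The map $f_{(b,t)}(x)$ is $C^\infty$ in $(t,x)$. Together with all its derivatives in $(t,x)$, it is continuous in $(b,t,x)$.
\end{hypothesis}

For a \emph{word} $w=a_1\cdots a_n$ put $f_w=f_{a_n}\circ\dots\circ f_{a_1}$. The \emph{orbit} of $x$ is the set of all points $f_w(x)$. A set is \emph{invariant} if every $f_a$ maps it into itself. The next hypothesis is a weak form of diffusivity.

\begin{hypothesis}\label{H2}
There is a compact connected invariant set $K$, with nonempty interior, in which every orbit is dense. Moreover $\partial_tf_a(x)\neq0$ for some $a\in A$ and $x\in K$, and the bi-Lipschitz constant $\Lambda(a)$ of $f_a|_K$ satisfies $\int\Lambda^{s_0}d\nu<\infty$ for some $s_0>0$.
\end{hypothesis}

The closure of $\Int K$ is invariant, so it equals $K$. In particular $\Lambda(a)$ bounds $\|df_a(x)^{\pm1}\|$ on $K$.

\begin{remark}[Diffusive noise]\label{diffusive}
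Let $f_a=g(\cdot,a)$, where $a$ is uniform in $(-\sigma,\sigma)^d$, the map $g$ is smooth up to the boundary of the cube, and $d_ag$ is invertible, as in \cite{LTT}. Let $K$ be the support of an ergodic stationary measure, and suppose that it is compact. Every nonempty closed invariant subset of $K$ has interior, hence positive measure, hence full measure. So all orbits are dense, and \ref{H1}--\ref{H2} hold if $K$ is connected. Otherwise $K$ has finitely many components, permuted cyclically, and \ref{H1}--\ref{H2} hold for an iterate on each of them.
\end{remark}

\begin{remark}[Stochastic flows]\label{sde}
Hypotheses \ref{H1}--\ref{H2} hold, with $K=M$, for the time-one map of a smooth elliptic Stratonovich equation on a closed manifold. Indeed, the driving Brownian motion $B$ has full support in the connected Polish space of geometric rough paths, and the flow depends continuously on $B$ with all its derivatives \cite{FV}. Take a smooth path $h$ with $\int_0^1|\dot h|^2=1$, and put $t=\int_0^1\dot h\,dB$ and $b=B-th$. Then $b$ and $t$ are independent, and $t$ enters the equation as a parameter in the drift. Smooth controls do not all give the same map, so $\partial_tf\not\equiv0$ for a suitable $h$. Orbits are dense by ellipticity, and the moment bound is classical \cite{Kun}.
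\end{remark}

\begin{definition}
A \emph{web} on $\Int K$ assigns to each $x$ a set $\cW(x)$ of $r\ge1$ distinct subspaces of $T_xM$, of a common dimension different from $0$ and $d$, which locally are the tangent spaces of $r$ smooth foliations. It is \emph{invariant} if $df_a\cW(x)=\cW(f_ax)$ for all $a\in A$ and $x\in\Int K$.
\end{definition}

A web does not depend on the noise, and it defines a foliation of a finite cover of $\Int K$.

\begin{hypothesis}\label{H3}
There is no invariant web on $\Int K$.
\end{hypothesis}

Let $\Omega=A^{\mathbb Z}$, with the measure $\PP=\nu^{\mathbb Z}$ and the shift $\theta$, and write $f^n_\omega=f_{\omega_{n-1}}\circ\dots\circ f_{\omega_0}$. Under \ref{H1}--\ref{H3} there is a unique stationary probability $\mu$ on $K$ (Proposition \ref{onepoint}). Let $\lambda_1\ge\dots\ge\lambda_d$ be its Lyapunov exponents.

\begin{hypothesis}\label{H4}
$\lambda_1>0$.
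\end{hypothesis}

\subsection{Quenched exponential mixing}
By the martingale theorem, the \emph{sample measures}
\[
\mu_\omega=\lim_{n\to\infty}(f^n_{\theta^{-n}\omega})_*\mu
\]
exist almost surely as weak limits \cite{Arn}. They depend only on the past $(\omega_j)_{j<0}$, and satisfy $(f_{\omega_0})_*\mu_\omega=\mu_{\theta\omega}$ and $\E\mu_\omega=\mu$. They are the random counterparts of SRB measures \cite{LY}, and are typically singular for dissipative systems. Let $m$ be the normalized volume on $K$.

\begin{theorem}\label{thm1}
Assume \ref{H1}--\ref{H4}, and let $\alpha\in(0,1]$. There are $\gamma>0$ and $D\in L^2(\PP)$ such that, for almost every $\omega$, all $\varphi,\psi\in C^\alpha(K)$ and all $n\ge0$,
\begin{equation}\label{mix}
\left|\int\varphi\cdot\psi\circ f^n_\omega\,d\eta-\int\varphi\,d\eta\int\psi\,d\mu_{\theta^n\omega}\right|
\le D(\omega)e^{-\gamma n}\|\varphi\|_{C^\alpha}\|\psi\|_{C^\alpha},
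\end{equation}
both for $\eta=\mu_\omega$ and for $\eta=m$.
\end{theorem}

The first choice of $\eta$ gives decay of correlations. The second shows that H\"older densities converge to the sample measures exponentially fast.

\subsection{The motion of several points}
The maps $f_a$ act diagonally on $M^p$. Let $P_p$ be the transition kernel of this \emph{$p$-point motion}. The measure
\begin{equation}\label{mup}
\mu_p:=\E\,\mu_\omega^{\otimes p}=\lim_{n\to\infty}\mu^{\otimes p}P_p^n
\end{equation}
is stationary for it. We call a word $w$ of length $n$ \emph{submersive} at $z\in M^p$ if the derivative of $f_w(z)\in M^p$ with respect to $(t_1,\dots,t_n)$ is onto. The existence of such words is the discrete-time form of H\"ormander's condition.

We call the system \emph{homogeneous} if $K=M=G/\Gamma$ and every $f_a$ normalizes the action of $G$, where $G$ is a connected noncompact simple Lie group with finite centre and $\Gamma$ is a cocompact lattice.

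\begin{theorem}\label{thm2}
Assume \ref{H1}--\ref{H4}, and suppose that the system is not homogeneous. Then there is a closed equivalence relation $Z\subset K^2$, whose classes $Z(x)$ are finite and satisfy $f_aZ(x)=Z(f_ax)$, with the following property. For $p\ge2$ let $K^{(p)}\subset K^p$ be the set of tuples of pairwise inequivalent points. Then:
\begin{enumerate}
\item every $z\in K^{(p)}$ admits a submersive word;
\item there are a continuous function $V_p\colon K^{(p)}\to[1,\infty)$ and constants $C,c>0$ such that, for all bounded measurable $\phi$, all $z\in K^{(p)}$ and all $n\ge0$,
\begin{equation}\label{geo}
|P_p^n\phi(z)-\mu_p(\phi)|\le Ce^{-cn}V_p(z)\sup|\phi|.
\end{equation}
\end{enumerate}
\end{theorem}

The relation $Z$ accounts for systems lifted to a finite cover.

\subsection{The Lyapunov spectrum}
We call the system \emph{algebraic} if the pull-backs $f_a^*$ preserve a finite-dimensional Lie algebra of vector fields on $\Int K$ that spans every tangent space. Homogeneous systems and random projective maps are examples.

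\begin{theorem}\label{thm3}
Assume \ref{H1}--\ref{H3}. Then $\lambda_1>\lambda_2>\dots>\lambda_d$, unless one of the following holds:
\begin{enumerate}
\item the system is algebraic, and is homogeneous if $\lambda_1>0$;
\item all $f_a$ preserve a common contact distribution on $\Int K$;
\item $K\neq M$, and all $f_a$ preserve a common almost complex structure on $\Int K$, defined up to sign.
\end{enumerate}
\end{theorem}

\subsection{Applications}

\begin{corollary}\label{cor1}
Every smooth elliptic stochastic flow on an even-dimensional sphere with $\lambda_1>0$ satisfies \eqref{mix} and has simple Lyapunov spectrum.
\end{corollary}

\begin{corollary}\label{cor2}
Let $f$ be a smooth diffeomorphism of $\R^d$ or $\mathbb T^d$, and let $f_a=f+a$ with $a$ uniform in $(-\sigma,\sigma)^d$. Let $\mu$ be an ergodic stationary measure with compact connected support $K$ and with $\lambda_1>0$. If no nonempty finite set of nonzero proper subspaces of $\R^d$ is invariant under all the matrices $df(x)$, $x\in K$, then \eqref{mix} holds.
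\end{corollary}

For instance, every H\'enon map $(x,y)\mapsto(1-c_1x^2+y,c_2x)$ with $c_1c_2\ne0$ satisfies the condition on $df$. The matrices $df(z)^{-1}df(z')$ are shears fixing the vertical line, and $df$ moves that line.

\begin{corollary}\label{cor3}
Assume \ref{H1}--\ref{H3} with $K=M$, and suppose that the maps $f_a$ preserve a symplectic form. If the system is not algebraic, then its exponents are distinct and nonzero, and \eqref{mix} holds.
\end{corollary}

From now on \ref{H1}--\ref{H3} are in force. The letters $C,c$ denote positive constants that may change from line to line.

\section{The vector fields of the noise}\label{s3}

The aim of this section is to attach a Lie algebra to the noise, and to translate \ref{H3} into a property of this algebra (Proposition \ref{nosub}).

\subsection{Jets and brackets}
Put
\[
X_a=(df_a)^{-1}\partial_tf_a,\qquad L=\operatorname{span}_\R\{f_w^*X_a: w\text{ a word, possibly empty},\ a\in A\},
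\]
where $f^*Y=(df)^{-1}(Y\circ f)$. Then $f_a^*L\subset L$. The curve $\tau\mapsto f_{(b,t)}^{-1}\circ f_{(b,t+\tau)}$ leaves the identity with velocity $X_a$, so for every vector field $Y$
\begin{equation}\label{dt}
\partial_t(f_a^*Y)=[X_a,f_a^*Y].
\end{equation}

For $z=(z_1,\dots,z_p)\in K^p$, let $J^k(z)$ be the space of simultaneous $k$-jets at $z_1,\dots,z_p$ of elements of $L$. Its dimension $r_k(z)$ is lower semicontinuous in $z$. Pull-back by $f_w$ embeds $J^k(f_wz)$ in $J^k(z)$, so
\begin{equation}\label{mono}
r_k(f_wz)\le r_k(z).
\end{equation}
Call $z$ \emph{regular} if, for all $k$ and $n$, equality holds for a dense set of words $w\in A^n$.

\begin{lemma}\label{regular}
For $p=1$, each $r_k$ is constant on $K$, so every point is regular. For any $p$, regular points have full measure for every stationary probability on $K^p$.
\end{lemma}
\begin{proof}
The subset of $K$ where $r_k$ is minimal is closed and invariant, so it is $K$. If $z$ has a stationary law and $w$ has law $\nu^n$, the two sides of \eqref{mono} have the same expectation. They are therefore equal almost surely. Finally, sets of full $\nu^n$-measure are dense.
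\end{proof}

\begin{lemma}\label{bracket}
If $z$ is regular and $X,Y\in L$, then the $k$-jet of $[X,Y]$ at $z$ belongs to $J^k(z)$.
\end{lemma}
\begin{proof}
By linearity and continuity we may assume that $X=f_w^*X_a$ and $r_{k+1}(f_{wa}z)=r_{k+1}(z)$. Then there is $Y'\in L$ such that $f_{wa}^*Y'$ and $Y$ have the same $(k+1)$-jet at $z$. Keep $Y'$ fixed and vary the coordinate $t$ of the letter $a$. The $k$-jet of $f_{wa}^*Y'$ at $z$ describes a curve in $J^k(z)$. By \eqref{dt}, its velocity is the $k$-jet of $[X,f_{wa}^*Y']$, which is that of $[X,Y]$.
\end{proof}

For regular $z$, the inverse limit $\fL(z)=\varprojlim J^k(z)$ is therefore a Lie algebra of $p$-tuples of formal vector fields. For a single point $x\in K$, let $\fL_0(x)$ be the subalgebra of elements vanishing at $x$. Since the ranks are constant, $f_w^*\colon\fL(f_wx)\to\fL(x)$ is an isomorphism that preserves the order of vanishing.

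The spaces $J^0(x)$ form a smooth invariant distribution on $\Int K$. It is nonzero by \ref{H2} and involutive by Lemma \ref{bracket}. Hence \ref{H3} gives
\begin{equation}\label{span}
J^0(x)=T_xM\qquad\text{for all }x\in K.
\end{equation}

\subsection{The one-point motion}

\begin{lemma}\label{sub}
Let $z\in K^p$.
\begin{enumerate}
\item If $r_0=pd$ on the orbit of $z$, then some word is submersive at $z$.
\item Let a word $w$ of length $n$ be submersive at $z$. There are neighbourhoods $O$ of $z$ and $O'$ of $f_wz$ in $M^p$ such that each point of $O$ is sent to each point of $O'$ by a submersive word of length $n$. This word differs from $w$ only in its $t$-coordinates, which depend smoothly on the two points. Moreover $P_p^n(z',\cdot)\ge c\vol|_{O'}$ for all $z'\in O$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $w=a_1\cdots a_n$, the derivative of $f_w(z)$ in $(t_1,\dots,t_n)$ has image $df_wR_w(z)$, where $R_w(z)$ is spanned by the vectors $(f^*_{a_1\cdots a_{j-1}}X_{a_j})(z)$. We have
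\[
R_{ww'}(z)=R_w(z)+(df_w)^{-1}R_{w'}(f_wz).
\]
If $w$ maximizes $\dim R_w(z)$, it follows that $df_wR_w(z)\supset J^0(f_wz)$. This proves (1). Part (2) follows from the inverse function theorem and a change of variables. Both are uniform over nearby values of $(b_1,\dots,b_n)$, and these values form a set of positive measure.
\end{proof}

Note that a word remains submersive when letters are added at either end, the starting point being changed accordingly.

By \eqref{span}, some $x_0\in K$ has a submersive word. Fix its endpoint $o$, and let $U$ be the orbit of $o$. A \emph{loop} is a word that fixes $o$.

\begin{proposition}\label{onepoint}
The set $U$ is open, connected, and dense in $K$. For $x\in K$ and $u\in U$, there are submersive words from $x$ to $u$ of every sufficiently large length. The kernel $P_1$ satisfies Doeblin's condition on $K$. All its powers have the same unique stationary probability $\mu$, which is equivalent to $\vol|_U$.
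\end{proposition}
\begin{proof}
Every orbit comes close to $x_0$. So every $x\in K$ is sent to $o$, and hence to any $u\in U$, by a submersive word. Taking $x=o$ shows that $U$ is open. It is dense by \ref{H2}.

Let $q$ be the greatest common divisor of the lengths of loops. For $x\in U$, all words from $x$ to $o$ have the same length modulo $q$. By Lemma \ref{sub}(2) and the density of $U$, the same is true of the submersive words from any $x\in K$ to $o$, and this residue is locally constant in $x$. As $K$ is connected, it is constant. But the residues at $x$ and $f_ax$ differ by one. So $q=1$, and there are loops of every large length. This proves the second assertion.

For large $n$, the set $\{f_w(o):w\in A^n\}\subset U$ is connected and contains $o$. These sets cover $U$, so $U$ is connected.

By compactness there are $n$ and a neighbourhood $O'$ of $o$ with $P_1^n(x,\cdot)\ge c\vol|_{O'}$ for all $x\in K$. This is Doeblin's condition, and it gives the existence and uniqueness of $\mu$. Lemma \ref{sub}(2) gives $\vol|_U\ll\mu$. The absolutely continuous part of $\mu|_U$ is then nonzero and stationary, so it equals $\mu$.
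\end{proof}

\subsection{Invariant plane fields}

\begin{lemma}\label{fields}
\begin{enumerate}
\item A finite set of subspaces of $T_oM$ of equal dimension, which is invariant under the derivatives of all loops, extends to a smooth invariant field of finite sets of subspaces on $\Int K$.
\item A measurable plane field $F$ with $df_aF(x)=F(f_ax)$ for $\nu\otimes\mu$-almost every $(a,x)$ agrees $\mu$-almost everywhere with a smooth invariant plane field on $\Int K$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Transport the set from $o$ to $u\in U$ along any word. The result does not depend on the word, because two such words can be completed to loops by a common word from $u$ to $o$. The field is invariant, and it is smooth on $U$ by Lemma \ref{sub}(2). Near $x\in\Int K$, pull it back by a word sending $x$ into $U$. This agrees with the given field on the dense set $U$, so it defines the extension.

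(2) Let $w$ be submersive at a point of $\Int K$. After a small change of its $b$-coordinates, the identity $F(x)=df_w(x)^{-1}F(f_wx)$ holds for $\mu$-almost every $x$ and almost every $(t_1,\dots,t_n)$. Locally we may replace $d$ of the coordinates $t_j$ by $y=f_w(x)$. By Fubini's theorem we can fix $y$ and the remaining $t_j$ so that the identity holds for $\mu$-almost every nearby $x$. Its right-hand side is now smooth in $x$. Since $\mu$ and $\nu$ have full support, these local fields fit together and are invariant.
\end{proof}

\begin{proposition}\label{nosub}
No nonempty finite family of subalgebras $\fb$ with $\fL_0(o)\subsetneq\fb\subsetneq\fL(o)$ is invariant under all loops.
\end{proposition}
\begin{proof}
Given such a family, keep only its members of one codimension. Their spaces of values at $o$ extend to an invariant field $\cW$ by Lemma \ref{fields}(1). Let $E$ be a branch of $\cW$ near $o$, corresponding to $\fb$. Differentiating $f_a^*\cW=\cW$ in $t$ shows that $X_a$ preserves all local branches. Hence every $X\in L$ does so: $[X,Y]$ is a section of $E$ whenever $Y$ is.

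Let $Y,Y'$ be sections of $E$, and choose $X,X'\in L$ with the same values at $o$. Then $[X-Y,X'-Y'](o)=0$, and therefore
\begin{equation}\label{levi}
[Y,Y'](o)\equiv-[X,X'](o)\pmod{E(o)}.
\end{equation}
Since $\fb\supset\fL_0(o)$, it contains the Taylor series of $X$ and $X'$. So the right-hand side lies in $E(o)$. Thus the Frobenius condition holds at $o$ for every branch. It holds on $U$ by invariance, and on $\Int K$ by continuity. This contradicts \ref{H3}.
\end{proof}

\section{Repulsion of nearby points}\label{s4}

In this section we obtain the Lyapunov function of Baxendale and Stroock \cite{BS}, with \ref{H3} in place of an assumption on the projective motion.

\begin{proposition}\label{repel}
Assume \ref{H4}. There is $s\in(0,1)$ such that, for all $n\ge0$, all unit vectors $v$ based in $K$ and all distinct $x,y\in K$,
\begin{align}
\E|df^n_\omega v|^{-s}&\le Ce^{-cn},\label{lin}\\
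\E\dist(f^n_\omega x,f^n_\omega y)^{-s}&\le Ce^{-cn}\dist(x,y)^{-s}+C.\label{nonlin}
\end{align}
\end{proposition}
\begin{proof}
We use the nonrandom filtration of Furstenberg and Kifer \cite[Theorem III.1.2]{Kif}. There are measurable invariant subbundles $TM=F_0\supsetneq\dots\supsetneq F_{r+1}=0$ and numbers $\lambda_1=\beta_0>\dots>\beta_r$ with the following property. For $\mu$-almost every $x$ and every $v\in F_i(x)\setminus F_{i+1}(x)$, almost surely $n^{-1}\log|df^n_\omega v|\to\beta_i$.

Let $F$ be the largest $F_i$ with $\beta_i\le0$, or zero if there is none. It differs from $TM$ by \ref{H4}, and we may take it smooth by Lemma \ref{fields}(2). The bracket induces an equivariant bundle map $\bigwedge^2F\to TM/F$. Write its image as $F'/F$. All Lyapunov exponents of $F$ are nonpositive. The same then holds for $\bigwedge^2F$, for its quotient $F'/F$, and for the extension $F'$. Hence $F'=F$ almost everywhere, so $F$ is integrable. By \ref{H3}, $F=0$.

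We claim that, for some $N$, the function $v\mapsto\E\log|df^N_\omega v|$ is positive on all unit vectors based in $K$. Otherwise, for each $N$ take a vector where it is nonpositive, and average the laws of the first $N$ steps of its motion on the unit tangent bundle. A limit point is a stationary probability $\pi$ with $\iint\log|df_av|\,d\nu\,d\pi\le0$. It projects to $\mu$. Since $F=0$, the growth rate of $\pi$-almost every vector is positive, contradicting Birkhoff's theorem.

By compactness, the function has a positive minimum. The inequality $e^{-su}\le1-su+s^2u^2e^{s|u|}$ and the moment bound in \ref{H2} now give $\sup_v\E|df^N_\omega v|^{-s}<1$ for small $s>0$. Iteration gives \eqref{lin}.

Suppose that $x$ and $y$ tend to a common point, and that the direction from $x$ to $y$ tends to $v$. The ratio $\dist(f^N_\omega x,f^N_\omega y)/\dist(x,y)$ then tends to $|df^N_\omega v|$, and it is always at least $\prod_{j<N}\Lambda(\omega_j)^{-1}$. By dominated convergence and compactness, there are $\kappa<1$ and $\delta>0$ such that
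\[
\E\dist(f^N_\omega x,f^N_\omega y)^{-s}\le\kappa\dist(x,y)^{-s}\qquad\text{if }0<\dist(x,y)<\delta.
\]
For $\dist(x,y)\ge\delta$ the left-hand side is bounded. Iteration gives \eqref{nonlin}.
\end{proof}

\section{Structure of the Lie algebra}\label{s5}

All the algebras $\fL(x)$, $x\in K$, are isomorphic to $\fL(o)$. We treat the finite-dimensional and the infinite-dimensional cases in turn.

\subsection{The finite-dimensional case}

\begin{lemma}\label{proj}
Suppose that $\xi$ is an immersion of $U$ into the projective space of a vector space $E$, and that $\xi\circ f_a=g_a\circ\xi$ for some $g_a\in GL(E)$. Then $\lambda_1\le0$.
\end{lemma}
\begin{proof}
We may assume that $\xi(U)$ spans $E$. Choose points $x_i\in U$ whose images are the lines through a basis of $E$, and small closed balls $B_i\subset U$ around them. There is $\delta>0$ such that each $g\in GL(E)$ satisfies, for at least one $i$, the bound $|gv|\ge\delta\|g\||v|$ for all $v\in\xi(x)$ and $x\in B_i$. At such points the projective action of $g$ has derivative at most $\delta^{-1}$.

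Hence $\|d(\xi\circ f^n_\omega)(x)\|\le C$ with $\mu\otimes\PP$-probability at least $c_0=\min_i\mu(B_i)$. By stationarity, $f^n_\omega x$ lies in a fixed compact subset of $U$ with probability at least $1-c_0/2$. So, for every $n$, we have $\|df^n_\omega(x)\|\le C$ with probability at least $c_0/2$.
\end{proof}

\begin{proposition}\label{finite}
If $\dim\fL(o)<\infty$, the system is algebraic. If moreover $\lambda_1>0$, it is homogeneous and the conclusion of Theorem \ref{thm1} holds.
\end{proposition}
\begin{proof}
For large $k$, the projection $J^{k+1}\to J^k$ is an isomorphism of vector bundles over $U$. If a vector field has its $(k+1)$-jet in $J^{k+1}$ at every point of $U$, its $k$-jet therefore solves a fixed linear differential equation along each curve in $U$. Since $U$ is connected and dense, such a field is determined on $K$ by its $k$-jet at $o$. By Lemma \ref{bracket} this applies to elements of $L$ and to their brackets. So $\fl=L|_K$ is a Lie algebra isomorphic to $\fL(o)$, and each $f_a^*$ is an automorphism of it. The system is algebraic. Put $\rho_a=(f_a^*)^{-1}\in\operatorname{Aut}(\fl)$, and assume from now on that $\lambda_1>0$.

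\emph{Step 1: the isotropy is trivial.} Let $\fh_x\subset\fl$ consist of the fields vanishing at $x$, so that $\fh_{f_ax}=\rho_a\fh_x$. By Proposition \ref{nosub}, the normalizer of $\fh_o$ is $\fh_o$ or $\fl$. The derivative of $x\mapsto\fh_x$ in the direction $X(x)$ is, up to sign, the map $\ad X\colon\fh_x\to\fl/\fh_x$. In the first case $x\mapsto\fh_x$ is thus an equivariant immersion of $U$ into a Grassmannian. Composing with the Pl\"ucker embedding contradicts Lemma \ref{proj}. In the second case $\fh_o$ is an ideal, so $\fh_x$ is constant on $U$, and hence zero. Thus $\fl$ defines a frame over $K$, in which $df_a$ is the matrix $\rho_a$.

\emph{Step 2: $\fl$ is simple.} Apply Proposition \ref{nosub} to the radical, to the derived algebra, and to the family of simple factors. It follows that $\fl$ is simple or abelian. Suppose that it is abelian. The coframe is then a closed $\fl$-valued $1$-form $\vartheta$ on $U$, and $f_a^*\vartheta=\rho_a\vartheta$. Its group of periods $\Pi$ is countable and satisfies $\rho_a\Pi\subset\Pi$. By Proposition \ref{nosub}, $\Pi$ is zero or spans $\fl$.

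If $\Pi=0$, a primitive of $\vartheta$ is an immersion $U\to\fl$ that intertwines the maps $f_a$ with affine maps. This contradicts Lemma \ref{proj}. If $\Pi$ spans $\fl$, then $\rho_a$ does not depend on $a$, because $A$ is connected. This single matrix has no nonzero proper invariant subspace, so all its eigenvalues have the same modulus. Since $f_aK\subset K$, we have $|\det\rho_a|\le1$. Hence $\lambda_1\le0$, again a contradiction.

\emph{Step 3: the system is homogeneous.} Automorphisms of $\fl$ preserve the Killing form, so $f_a$ preserves the volume defined by the frame. The relatively open set $K\setminus f_aK$ is then null, hence empty. Thus $f_aK=K$ for all $a$. Every point of $K$ is sent into $\Int K$ by some word, so $K$ is open and $K=M$.

The algebra $\fl$ now integrates to an effective, transitive and locally free action of a connected simple Lie group $G$, and $M=G/\Gamma$. The group is noncompact because $\lambda_1>0$. By Borel's density theorem the normalizer $N_G(\Gamma)$ is discrete. So the centralizer of $G$ in $\operatorname{Diff}(M)$, which is isomorphic to $N_G(\Gamma)/\Gamma$, is finite. In particular $G$ has finite centre.

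\emph{Step 4: mixing.} Here $\mu_\omega=\mu$ is the Haar measure, and $m$ has a smooth density with respect to it. It suffices to treat $\eta=\mu$. The group $\operatorname{Out}(\fl)$ is finite, so $G$ has finite index in its normalizer in $\operatorname{Diff}(M)$. Hence $f^n_\omega=g_n\circ\phi_n$, where $g_n\in G$ and $\phi_n$ belongs to a fixed finite set of diffeomorphisms preserving $\mu$. The decay of matrix coefficients \cite[\S2.4 and Appendix]{KM} gives $\kappa>0$ such that
\[
\left|\int\varphi\cdot\psi\circ g\,d\mu-\mu(\varphi)\mu(\psi)\right|\le C\|\Ad g\|^{-\kappa}\|\varphi\|_{C^\alpha}\|\psi\|_{C^\alpha}\qquad(g\in G).
\]
We may assume $2\kappa\le s$. The norm $\|\Ad g_n\|$ is comparable to $\|df^n_\omega(o)\|$. By \eqref{lin}, $D=C\sum_ne^{\gamma n}\|\Ad g_n\|^{-\kappa}$ belongs to $L^2(\PP)$ for small $\gamma>0$.
\end{proof}

\subsection{The infinite-dimensional case}
For the rest of this section, $\dim\fL(o)=\infty$. Write $\fL=\fL(o)$, $\fL_0=\fL_0(o)$ and $V=T_oM$. The next two lemmas then hold at every point of $K$, by isomorphism. They are versions of facts about primitive Lie algebras \cite{Gui1,Gui2}. We prove them because Proposition \ref{nosub} is a priori weaker than primitivity.

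We give $\fL(z)$ the inverse limit topology. Its continuous dual is $\fL(z)^*=\bigcup_kJ^k(z)^*$, and $\fL(z)$ is the full algebraic dual of $\fL(z)^*$. Call a subspace of $\fL$ \emph{transitive} if its values at $o$ fill $V$.

Suppose that $X$ vanishes to order exactly $n\ge1$, with leading homogeneous term $T$, and that $Y(o)=v$. Then
\begin{equation}\label{lead}
[Y,X]=\partial_vT+\text{terms of degree at least }n.
\end{equation}
Consequently a nonzero ideal is never contained in $\fL_0$, and an element of $\fL_0$ that commutes with a transitive subspace is zero.

\begin{lemma}\label{prime}
Every nonzero ideal of $\fL$ is transitive. If $I$ and $I'$ are nonzero ideals, then $[I,I']\ne0$.
\end{lemma}
\begin{proof}
First, two transitive ideals $I,I'$ cannot commute. Otherwise $I\cap\fL_0=0$ and $\fL_0$ acts faithfully on $I$, so that $\dim\fL\le d+d^2$. It remains to prove the first assertion, and it suffices to do so for closed ideals.

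The leading terms of a closed ideal span a graded subspace of $S(V^*)\otimes V$, which is stable under all $\partial_v$ by \eqref{lead}. Its annihilator is a submodule of the Noetherian $S(V)$-module $S(V)\otimes V^*$. Nested closed ideals with the same leading terms are equal. Hence descending chains of closed ideals stabilize, and every nonzero closed ideal contains a minimal one. Distinct minimal closed ideals commute.

The sum $\mathfrak a$ of the abelian minimal closed ideals is an abelian ideal, invariant under loops. If it were nonzero, Proposition \ref{nosub} would give $\mathfrak a+\fL_0=\fL$, contrary to the first paragraph. So no minimal closed ideal is abelian.

There are only finitely many minimal closed ideals. Indeed, if $I_1,I_2,\dots$ were distinct ones, the closures of $\sum_{j\ge n}I_j$ would decrease strictly, since $I_n$ commutes with all later terms but not with itself. The subalgebras $I_j+\fL_0$ thus form a finite family invariant under loops. By Proposition \ref{nosub}, they all equal $\fL$.
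\end{proof}

The next lemma recovers the point $o$ from the topological Lie algebra $\fL$. Call $X\in\fL$ \emph{locally finite} if, for every $\xi\in\fL^*$, the functionals $\xi\circ(\ad X)^n$, $n\ge0$, span a finite-dimensional space.

\begin{lemma}\label{locfin}
The locally finite elements are exactly those of $\fL_0$. Moreover $\fL_0$ is a maximal subalgebra, and for each nonzero $v\in V$ some $X\in\fL_0$ has $DX(o)v\neq0$.
\end{lemma}
\begin{proof}
If $X\in\fL_0$, then $\ad X$ acts on each $J^k(o)$, so $X$ is locally finite. Let $\mathfrak s$ be the span of all locally finite elements. It contains $\fL_0$, so it is closed, and it is invariant under all topological automorphisms of $\fL$.

Let $X$ be locally finite. Each jet of $(\ad X)^nY$ grows at most exponentially in $n$, so the series $e^{\tau\ad X}Y$ converges absolutely in every $J^k(o)$. The operator $e^{\tau\ad X}$ is continuous, since it is the transpose of an operator on $\fL^*$. By the Leibniz rule it is an automorphism. It therefore preserves $\mathfrak s$, and differentiation gives $[X,\mathfrak s]\subset\mathfrak s$. So $\mathfrak s$ is a subalgebra. By Proposition \ref{nosub} it is $\fL_0$ or $\fL$.

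If $\mathfrak s=\fL$, choose locally finite $X_1,\dots,X_d$ whose values form a basis of $V$. The functionals
\[
Y\mapsto\xi\big(((\ad X_1)^{n_1}\cdots(\ad X_d)^{n_d}Y)(o)\big),\qquad\xi\in V^*,\ n_i\ge0,
\]
span a finite-dimensional space, by $d$ applications of local finiteness. By \eqref{lead} they separate the points of $\fL$. This contradicts $\dim\fL=\infty$, so $\mathfrak s=\fL_0$.

Now let $\fb\supset\fL_0$ be a proper subalgebra. Let $N_0\subset\fL^*$ be its annihilator, and let $N_{k+1}$ be the span of $N_k$ and $N_k\circ\ad\fL$. By induction, $N_k$ is contained in $J^k(o)^*$ and is invariant under $\ad\fb$. The annihilator of $\bigcup_kN_k$ is an ideal contained in $\fb$. It is not transitive, so it is zero by Lemma \ref{prime}. Hence $\bigcup_kN_k=\fL^*$. Every element of $\fb$ is then locally finite, so $\fb=\fL_0$.

Finally, $\fL_0$ is nonzero and so is not an ideal. By maximality it equals its normalizer. This is the last assertion.
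\end{proof}

\subsection{Independence of several points}
Define
\[
Z=\{(x,y)\in K^2: r_0(x,y)=d\}.
\]
By \eqref{span}, $(x,y)\in Z$ if and only if the same elements of $L$ vanish at $x$ and at $y$. So $Z$ is an equivalence relation. It is closed by semicontinuity and invariant by \eqref{mono}.

\begin{lemma}\label{Z}
The classes $Z(x)$ are finite, depend continuously on $x$, and satisfy $f_aZ(x)=Z(f_ax)$. In particular the sets $K^{(p)}$ are invariant.
\end{lemma}
\begin{proof}
Suppose that $(x_n,y_n)\in Z$ tends to $(x,x)$, with $x_n\ne y_n$, and that the direction from $x_n$ to $y_n$ tends to $v$. By Lemma \ref{locfin} there is $X\in L$ with $X(x)=0$ and $DX(x)v\ne0$. Adding small multiples of $d$ fields of $L$ that span $T_xM$, we get $X_n\in L$ with $X_n(x_n)=0$ and $X_n\to X$ in $C^1$ near $x$. Then $X_n(y_n)=0$ as well, so $DX(x)v=0$. This is a contradiction.

Distinct equivalent points are therefore uniformly separated. The cardinality of $Z(x)$ is bounded, upper semicontinuous, and nondecreasing along orbits. The set where it is maximal is closed and invariant, so the cardinality is constant. All assertions follow.
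\end{proof}

\begin{proposition}\label{goursat}
If $z\in K^{(p)}$ is regular, then $r_0(z)=pd$.
\end{proposition}
\begin{proof}
Write the elements of $\fL(z)$ as $X=(X_1,\dots,X_p)$. Each projection $\fL(z)\to\fL(z_j)$ is the transpose of an injection $\fL(z_j)^*\to\fL(z)^*$. Hence it is onto, and every continuous functional vanishing on its kernel comes from $\fL(z_j)^*$. For $i\ne j$ consider the ideal
\[
I_{ij}=\{X_i: X\in\fL(z),\ X_j=0\}\subset\fL(z_i).
\]

Suppose that $I_{ij}=0$. Then $X_j\mapsto X_i$ is a well-defined surjective homomorphism $\fL(z_j)\to\fL(z_i)$, whose transpose embeds $\fL(z_i)^*$ in $\fL(z_j)^*$. It thus sends locally finite elements to locally finite elements. By Lemma \ref{locfin}, every field of $L$ that vanishes at $z_j$ also vanishes at $z_i$. This means that $r_0(z_i,z_j)=d$, contrary to $z\in K^{(p)}$.

So all $I_{ij}$ are nonzero. Fix $i$, and take an iterated bracket of the $p-1$ ideals $I_{ij}$, $j\neq i$. By Lemma \ref{prime} it is a nonzero ideal, hence transitive. Its elements are $i$-th components of elements of $\fL(z)$ whose other components all vanish. Therefore $J^0(z)$ contains the $i$-th factor $T_{z_i}M$, for every $i$.
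\end{proof}

\section{Quenched exponential mixing}\label{s6}

In this section we prove Theorems \ref{thm1} and \ref{thm2}. We assume \ref{H4}, and by Proposition \ref{finite} we may assume that $\dim\fL(o)=\infty$.

\subsection{Finitely many ergodic components}
With $s$ as in Proposition \ref{repel}, put
\[
V_p(z)=1+\sum_{i<j}\ \sum_{x\in Z(z_i)}\dist(x,z_j)^{-s}.
\]
By Lemma \ref{Z}, this is a continuous function from $K^p$ to $[1,\infty]$, which is finite exactly on $K^{(p)}$. The same lemma and \eqref{nonlin} give a constant $C_0=C_0(p)$ such that
\begin{equation}\label{drift}
P_p^nV_p\le C_0e^{-cn}V_p+C_0\qquad(n\ge0).
\end{equation}
We record three consequences, valid for $P_p$ and for its powers. First, by the Krylov--Bogolyubov argument, every nonempty closed invariant subset of $K^{(p)}$ carries a stationary probability. Here and below, closedness is relative to $K^{(p)}$. Second, for every probability $\pi$ on $K^{(p)}$ and every $R$, bounded convergence gives
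\[
\limsup_{n\to\infty}\int P_p^n\min(V_p,R)\,d\pi\le C_0.
\]
So stationary probabilities on $K^{(p)}$ satisfy $\pi(V_p)\le C_0$. Third, $\mu$ has no atoms, so we may take $\pi=\mu^{\otimes p}$. By \eqref{mup},
\begin{equation}\label{muV}
\mu_p(V_p)\le C_0,\qquad\mu_p(K^{(p)})=1.
\end{equation}

\begin{proposition}\label{access}
Every $z\in K^{(p)}$ admits a submersive word.
\end{proposition}
\begin{proof}
The set $\{z\in K^{(p)}:r_0(z)<pd\}$ is closed and invariant. If it were nonempty, it would carry a stationary probability. It would then contain a regular point by Lemma \ref{regular}, contrary to Proposition \ref{goursat}. So it is empty, and Lemma \ref{sub}(1) applies.
\end{proof}

Fix $q\ge1$. A \emph{$q$-word} is a word whose length is divisible by $q$, and a set is \emph{$q$-invariant} if all $q$-words map it into itself.

\begin{lemma}\label{components}
\begin{enumerate}
\item A nonempty closed $q$-invariant set $T\subset K^{(p)}$ has nonempty interior in $M^p$, and $\mu_p(T)>0$.
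\item The kernel $P_p^q$ has finitely many ergodic stationary probabilities on $K^{(p)}$. Their supports are disjoint, and each of them has positive weight in $\mu_p$. Every point of $K^{(p)}$ is sent into one of these supports by some $q$-word.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The interior is nonempty by Proposition \ref{access}, so $\mu^{\otimes p}(T)>0$. By invariance, $(\mu^{\otimes p}P_p^{qn})(T)\ge\mu^{\otimes p}(T)$ for all $n$. The set $T\cup(K^p\setminus K^{(p)})$ is compact. Now \eqref{mup} and \eqref{muV} give $\mu_p(T)>0$.

(2) Cover the compact set $\{V_p\le2C_0\}$ by finitely many sets $O$ from Lemma \ref{sub}(2), associated with $q$-words. Every stationary probability charges one of them, and so dominates a multiple of volume on the corresponding $O'$. Distinct ergodic probabilities are mutually singular, so there are finitely many. The same argument, at a common point of two supports, shows that the supports are disjoint. They are closed and $q$-invariant, so (1) applies to them. Finally, the closure of the orbit of any point under $q$-words carries a stationary probability. It therefore contains one of the supports, and the orbit enters the interior of that support.
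\end{proof}

\subsection{The road colouring argument}
Let $\Theta_p(\omega,z)=(\theta\omega,f_{\omega_0}z)$, with the invariant measure $\hat\mu_p=\mu_\omega^{\otimes p}\,d\PP(\omega)$. This is the natural extension of the one-sided skew product with the measure $\nu^{\mathbb N}\otimes\mu_p$. The ergodic components of $\Theta_p^q$ correspond to those of $\mu_p$ under $P_p^q$; see \cite[Chapter I]{Kif} and \cite[Chapters 1--2]{Arn}. In particular $\Theta_1^q$ is ergodic.

\begin{proposition}\label{road}
For every $q$, the kernel $P_2^q$ has only one stationary probability on $K^{(2)}$.
\end{proposition}
\begin{proof}
Let $S_1,\dots,S_r$ be the supports of the ergodic ones. Colour a pair by putting $\chi(x,y)=i$ on $S_i$, and $\chi=0$ elsewhere. The sets $\Omega\times S_i$ are the ergodic components of $\Theta_2^q$. The swap $(x,y)\mapsto(y,x)$ permutes them.

\emph{Step 1: the sample measure splits into classes of equal weight.} Consider the pseudometric
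\[
\Delta_\omega(x,x')=\mu_\omega\{y:\chi(x,y)\neq\chi(x',y)\}.
\]
As a function of $(\omega,x,x')$, it is invariant under $\Theta_2^q$ almost everywhere. So it equals a constant $\delta_i$ almost everywhere on $\Omega\times S_i$. Let $S^0$ be the union of the $S_i$ with $\delta_i=0$, and $S^+$ the union of the others. Both sets are closed, symmetric and $q$-invariant.

The pseudometric is separable, because $L^1(\mu_\omega)$ is. So balls centred at $\mu_\omega$-typical points have positive measure. If the radius is less than all positive $\delta_i$, such a ball agrees, up to a null set, with the class $\{x':\Delta_\omega(x,x')=0\}$. The measure of the class of $x$ is thus a positive function of $(\omega,x)$. It is invariant under $\Theta_1^q$, hence constant. We conclude that there is an integer $\ell$ such that almost every $\mu_\omega$ is carried by $\ell$ classes of measure $1/\ell$.

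If $\ell=1$, then $\chi(x,y)$ is $\mu_\omega^{\otimes2}$-almost everywhere independent of $x$. By the swap symmetry it is also independent of $y$. Its value is a $\theta^q$-invariant function of $\omega$, hence constant, and $r=1$. It remains to exclude $\ell\ge2$, which we now assume.

\emph{Step 2: from almost every configuration to every configuration.} Consider the closed $q$-invariant sets
\begin{align*}
T_p&=\{z\in K^{(p)}:(z_i,z_j)\in S^+\text{ for all }i\ne j\},\\
T'&=\{(x,y,z)\in K^{(3)}:(x,y)\in S^0,\ (y,z)\in S^0,\ (x,z)\in S^+\}.
\end{align*}
Since there are exactly $\ell$ classes, $\mu_\ell(T_\ell)>0$ and $\mu_{\ell+1}(T_{\ell+1})=0$. The triangle inequality gives $\mu_3(T')=0$. By Lemma \ref{components}(1),
\begin{equation}\label{empty}
\Int T_\ell\ne\emptyset,\qquad T_{\ell+1}=\emptyset,\qquad T'=\emptyset.
\end{equation}

\emph{Step 3: stable pairs.} Call a pair in $K^{(2)}$ \emph{stable} if no $q$-word sends it into $S^+$. We claim that if $(x,y,z)\in K^{(3)}$, and $(x,y)$ and $(y,z)$ are stable, then $(x,z)$ is stable. Otherwise take a $q$-word sending $(x,z)$ into $S^+$. By Lemma \ref{components}(2), we can prolong it until first $(x,y)$ and then $(y,z)$ lands in $S^0\cup S^+$. By stability both land in $S^0$. The image of the triple then lies in $T'$, contrary to \eqref{empty}.

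Next let $u\in U$. By Proposition \ref{onepoint}, a $q$-word sends the first coordinate of an interior point of $T_\ell$ to $u$. The maps $f_w$ are open, so there are a neighbourhood $O_u\subset U$ of $u$ and points $z_2,\dots,z_\ell$ such that $(x,z_2,\dots,z_\ell)\in T_\ell$ for all $x\in O_u$. Every pair $(x,x')\in O_u^2\cap K^{(2)}$ is stable. Indeed, a $q$-word sending it into $S^+$ would send $(x,x',z_2,\dots,z_\ell)$ into $T_{\ell+1}$.

Since $U$ is connected, any two $Z$-inequivalent points of $U$ are joined by a finite chain of overlapping sets $O_u$. The classes of $Z$ are finite, so we can choose points in the overlaps that are inequivalent to each other and to the endpoints. By the claim, every pair in $U^2\cap K^{(2)}$ is stable. But $S^+$ is nonempty because $\ell\ge2$. It has interior by Lemma \ref{components}(1), so it meets $U^2$. This is a contradiction.
\end{proof}

\subsection{Exponential rates}

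\begin{lemma}\label{harris}
If every power of $P_p$ has only one stationary probability on $K^{(p)}$, then \eqref{geo} holds.
\end{lemma}
\begin{proof}
Take a point in the support of $\mu_p$ in $K^{(p)}$, and a submersive word at that point. Let $n_0$ be its length, $z_*$ its endpoint, and $O$ the neighbourhood given by Lemma \ref{sub}(2). For any $q$ and any $z\in K^{(p)}$, the closure of the orbit of $z$ under $q$-words contains the support of $\mu_p$. So this orbit enters $O$, and $z$ is sent to $z_*$ by a submersive word of length congruent to $n_0$ modulo $q$.

In particular, some word of length $q_0\ge1$ fixes $z_*$. Take $q=q_0$ and append copies of this word. Then each $z$ is sent to $z_*$ by submersive words of every large length congruent to $n_0$ modulo $q_0$. By compactness, there are arbitrarily large $n$ and neighbourhoods $O'$ of $z_*$ such that
\[
P_p^n(z,\cdot)\ge c_n\vol|_{O'}\quad\text{whenever }V_p(z)\le5C_0,
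\]
with $c_n>0$. By \eqref{drift} we can also arrange that $P_p^nV_p\le\frac12V_p+C_0$.

Harris' theorem \cite{HM} states that a kernel $Q$ with $QV\le\frac12V+C_0$, which is uniformly minorized on $\{V\le R\}$ for some $R>4C_0$, converges exponentially fast to its stationary probability in the $V$-weighted supremum norm. We apply it to $Q=P_p^n$. Intermediate times are covered because $P_p$ does not increase $\sup|\phi|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Proposition \ref{road} and Lemma \ref{harris}, \eqref{geo} holds for $p=2$. We conclude by the second moment argument of \cite{DKK}.

For bounded measurable $\varphi,\psi$, let $\Cor_n(\varphi,\psi)$ be the expression inside the absolute value in \eqref{mix}. It equals $\int\psi\circ f^n_\omega\,d\zeta$, where $\zeta=\varphi\eta-\eta(\varphi)\mu_\omega$. The signed measure $\zeta$ has total mass zero and depends only on the past. Put $\tilde V(x,y)=\min\{V_2(x,y),V_2(y,x)\}$. The function $P_2^n(\psi\otimes\psi)$ is symmetric, so \eqref{geo} gives
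\begin{align*}
\E|\Cor_n(\varphi,\psi)|^2&=\E\iint\big(P_2^n(\psi\otimes\psi)-\mu_2(\psi\otimes\psi)\big)\,d\zeta\,d\zeta\\
&\le Ce^{-cn}\sup|\varphi|^2\sup|\psi|^2\ \E\int\tilde V\,d(\eta+\mu_\omega)^{\otimes2}.
\end{align*}
The last expectation is finite. This follows from \eqref{muV} and from $\sup_x\int V_2(x,y)\,dm(y)<\infty$, which holds because $s<1$.

Now partition $K$ into at most $C\varepsilon^{-d}$ Borel sets $Q_i$ of diameter at most $\varepsilon=e^{-cn/(8d)}$. Approximating $\varphi$ and $\psi$ by constants on these sets gives $|\Cor_n(\varphi,\psi)|\le D_n\|\varphi\|_{C^\alpha}\|\psi\|_{C^\alpha}$, where
\[
D_n=C\varepsilon^\alpha+\sum_{i,j}|\Cor_n(1_{Q_i},1_{Q_j})|,\qquad\|D_n\|_{L^2}\le C\varepsilon^\alpha+Ce^{-cn/4}.
\]
For small $\gamma>0$, the sum $D=\sum_ne^{\gamma n}D_n$ belongs to $L^2(\PP)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Lemma \ref{Z} and Proposition \ref{access} give everything except \eqref{geo}. Apply \eqref{mix} in each coordinate to observables of the form $h(\omega)\varphi_1(z_1)\cdots\varphi_p(z_p)$, with $h$ bounded and $\varphi_i$ Lipschitz. Their span is dense in $L^2(\hat\mu_p)$, and $\theta$ is mixing. Hence $\Theta_p$ is mixing, and $\mu_p$ is ergodic for every power of $P_p$. By Lemma \ref{components}(2) it is the only stationary probability of that power on $K^{(p)}$. Lemma \ref{harris} completes the proof.
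\end{proof}

\section{Simplicity of the Lyapunov spectrum}\label{s7}

We now drop \ref{H4}. We shall use Cartan's classification \cite{Car}, in its real form \cite{MT,Shn}. Let $\fL$ be a closed, transitive, infinite-dimensional Lie algebra of formal vector fields on $V=\R^d$, whose isotropy subalgebra $\fL_0$ is maximal. Let $\fg\subset\mathfrak{gl}(V)$ consist of the linear parts of the elements of $\fL_0$. The fourteen classes in the classification fall into three groups:
\begin{itemize}
\item[(R)] $\fg$ is $\mathfrak{gl}(V)$, $\mathfrak{sl}(V)$, $\mathfrak{sp}(V)$ or $\mathfrak{sp}(V)\oplus\R\,\mathrm{Id}$;
\item[(K)] $\fL$ is the algebra of formal contact vector fields, and the contact hyperplane is the only $\fg$-invariant hyperplane;
\item[(C)] $\fL$ consists of formal holomorphic vector fields, and the commutant of $\fg$ in $\operatorname{End}(V)$ is isomorphic to $\mathbb C$.
\end{itemize}

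We shall also use the theorem of Guivarc'h--Raugi and Gol'dsheid--Margulis \cite{GR,GM}; see \cite[Chapter 10]{BQ}. Let $H$ be $PGL_d(\R)$, or the group $PGSp_d(\R)$ of symplectic similitudes modulo scalars. Consider a product of independent, identically distributed elements of $H$, whose law has a finite logarithmic moment and generates a Zariski dense semigroup. Then all ratios of consecutive singular values of the product grow at positive exponential rates.

\begin{proof}[Proof of Theorem \ref{thm3}]
We may assume $d\ge2$. If $\dim\fL(o)<\infty$, Proposition \ref{finite} gives (1). Otherwise the classification applies, by Lemma \ref{locfin}. Since $r_1$ is constant, the algebras $\fg(x)$ depend smoothly on $x\in\Int K$. The derivative $df_a$ conjugates $\fg(x)$ to $\fg(f_ax)$.

In case (K), the contact hyperplane at $o$ is invariant under loops. It extends to an invariant distribution by Lemma \ref{fields}(1). Formula \eqref{levi} shows that the Levi form of this distribution at $o$ is that of the formal contact structure. So it is nondegenerate at $o$, and by invariance everywhere. This gives (2).

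In case (C), the commutant of $\fg(x)$ contains exactly two complex structures $\pm\mathcal J(x)$, and this pair is invariant. Differentiating in $t$, we see that the fields of $L$ preserve $\mathcal J$ on a double cover. The infinitesimal automorphisms of a closed almost complex manifold form a finite-dimensional space \cite[\S I.4]{Kob}. So $K\ne M$, and (3) holds.

In case (R), let $\mathcal P\to\Int K$ be the principal bundle of frames modulo scalars, with group $H=PGL_d(\R)$. In the two symplectic cases, $\fg(x)$ determines a symplectic form up to a scalar. We then keep only the conformally symplectic frames, and take $H=PGSp_d(\R)$. The maps $f_a$ lift to $\mathcal P$. The lifts of the fields of $L$ span all tangent spaces of $\mathcal P$, by \eqref{span} and because $\fg(x)$ maps onto the Lie algebra of $H$. So the proof of Lemma \ref{sub} applies on $\mathcal P$. It gives a loop, of some length $N$, that is submersive at a frame over $o$.

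Choose a measurable section of $\mathcal P$ through this frame, smooth near $o$. In this section, $df^N_\omega(x)$ is an element $h(x,\omega)$ of $H$. There are a small ball $O$ around $o$ and $\varepsilon>0$ such that
\[
\text{the law of }(f^N_\omega x,\,h(x,\omega))\text{ dominates }\varepsilon\,m_O\otimes m_H\qquad\text{for all }x\in O.
\]
Here $m_O$ is normalized volume on $O$, and $m_H$ is normalized Haar measure on some relatively compact open subset of $H$.

Start with $x$ distributed according to $\mu$, and proceed in steps of length $N$. We use the splitting construction for Markov chains. With the help of independent auxiliary variables, mark each step that starts in $O$ with probability $\varepsilon$, in such a way that the outcome of a marked step has law $m_O\otimes m_H$ independently of the past. Let $\tau_1<\tau_2<\cdots$ be the times at which marked steps end. They are stopping times, and their increments are independent and identically distributed. By Doeblin's condition the increments have finite mean.

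Let $G_j\in H$ be the derivative between times $\tau_j$ and $\tau_{j+1}$. The endpoint and the matrix of a marked step are independent, so the $G_j$ are independent and identically distributed. The last factor of $G_j$ has law $m_H$ and is independent of the other factors. So the law of $G_j$ is absolutely continuous, and its support is Zariski dense. The section is bounded on $O$, so
\[
\log\big(\|G_j\|\,\|G_j^{-1}\|\big)\le C+2\sum_{\tau_j\le n<\tau_{j+1}}\log\Lambda(\omega_n),
\]
which is integrable by Wald's identity.

The ratio of the $i$-th and $(i+1)$-th singular values of $G_j\cdots G_1$ therefore grows at a positive exponential rate in $j$. By Oseledets' theorem, this rate equals $(\lambda_i-\lambda_{i+1})\,\E(\tau_2-\tau_1)$. Hence $\lambda_i>\lambda_{i+1}$ for every $i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Hypotheses \ref{H1}--\ref{H2} hold by Remark \ref{sde}. The sphere is simply connected, so a web would split its tangent bundle into two oriented subbundles of smaller rank. Their Euler classes vanish, while their product is the nonzero Euler class of the sphere. So \ref{H3} holds, and Theorem \ref{thm1} applies. An even-dimensional sphere is not parallelizable and has no contact structure, so Theorem \ref{thm3} gives simplicity.
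\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Hypotheses \ref{H1}--\ref{H2} hold by Remark \ref{diffusive}. Let $\cW$ be an invariant web. Then $\cW(f(x)+a)=df(x)\cW(x)$ does not depend on $a$. So $\cW$ is locally constant on the open set $f(\Int K)+(-\sigma,\sigma)^d$. This set equals $f(K)+(-\sigma,\sigma)^d$, which is connected and dense in $K$. Hence $\cW$ is constant, and is invariant under all $df(x)$, $x\in K$. This is excluded, so \ref{H3} holds and Theorem \ref{thm1} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
The dimension is even and $K=M$, so the spectrum is simple by Theorem \ref{thm3}. It is symmetric about zero. Hence no exponent vanishes and $\lambda_1>0$, and Theorem \ref{thm1} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arn} L. Arnold, \emph{Random Dynamical Systems}, Springer, 1998.

\bibitem{BS} P. Baxendale and D. Stroock, Large deviations and stochastic flows of diffeomorphisms, \emph{Probab. Theory Related Fields} 80 (1988).

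\bibitem{BBPS} J. Bedrossian, A. Blumenthal and S. Punshon-Smith, Almost-sure exponential mixing of passive scalars by the stochastic Navier--Stokes equations, \emph{Ann. Probab.} 50 (2022).

\bibitem{BQ} Y. Benoist and J.-F. Quint, \emph{Random Walks on Reductive Groups}, Springer, 2016.

\bibitem{BCG} A. Blumenthal, M. Coti Zelati and R. Gvalani, Exponential mixing for random dynamical systems and an example of Pierrehumbert, \emph{Ann. Probab.} 51 (2023).

\bibitem{BEFR} A. Brown, A. Eskin, S. Filip and F. Rodriguez Hertz, Absolute continuity of invariant measures for random diffeomorphisms, arXiv:2610.22654.

\bibitem{Car} \'E. Cartan, Les groupes de transformations continus, infinis, simples, \emph{Ann. Sci. \'Ecole Norm. Sup.} 26 (1909).

\bibitem{CKK} K. Culik, J. Karhum\"aki and J. Kari, A note on synchronized automata and road coloring problem, \emph{Internat. J. Found. Comput. Sci.} 13 (2002).

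\bibitem{DD1} J. DeWitt and D. Dolgopyat, Expanding on average diffeomorphisms of surfaces: exponential mixing, arXiv:2410.08445.

\bibitem{DD2} J. DeWitt and D. Dolgopyat, Conservative coexpanding on average diffeomorphisms, arXiv:2503.06855.

\bibitem{DDZ} J. DeWitt, D. Dolgopyat and Z. Zhang, Ergodicity of (co)expanding on average random dynamical systems, arXiv:2605.21199.

\bibitem{DKK} D. Dolgopyat, V. Kaloshin and L. Koralov, Sample path properties of the stochastic flows, \emph{Ann. Probab.} 32 (2004).

\bibitem{Fri} J. Friedman, On the road coloring problem, \emph{Proc. Amer. Math. Soc.} 110 (1990).

\bibitem{FV} P. Friz and N. Victoir, \emph{Multidimensional Stochastic Processes as Rough Paths}, Cambridge Univ. Press, 2010.

\bibitem{GM} I. Gol'dsheid and G. Margulis, Lyapunov indices of a product of random matrices, \emph{Russian Math. Surveys} 44 (1989).

\bibitem{Gui1} V. Guillemin, A Jordan--H\"older decomposition for a certain class of infinite dimensional Lie algebras, \emph{J. Differential Geom.} 2 (1968).

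\bibitem{Gui2} V. Guillemin, Infinite dimensional primitive Lie algebras, \emph{J. Differential Geom.} 4 (1970).

\bibitem{GR} Y. Guivarc'h and A. Raugi, Fronti\`ere de Furstenberg, propri\'et\'es de contraction et th\'eor\`emes de convergence, \emph{Z. Wahrsch. Verw. Gebiete} 69 (1985).

\bibitem{HM} M. Hairer and J. Mattingly, Yet another look at Harris' ergodic theorem for Markov chains, in \emph{Seminar on Stochastic Analysis, Random Fields and Applications VI}, Birkh\"auser, 2011.

\bibitem{Kif} Y. Kifer, \emph{Ergodic Theory of Random Transformations}, Birkh\"auser, 1986.

\bibitem{KM} D. Kleinbock and G. Margulis, Bounded orbits of nonquasiunipotent flows on homogeneous spaces, \emph{Amer. Math. Soc. Transl. Ser. 2} 171 (1996).

\bibitem{Kob} S. Kobayashi, \emph{Transformation Groups in Differential Geometry}, Springer, 1972.

\bibitem{Kun} H. Kunita, \emph{Stochastic Flows and Stochastic Differential Equations}, Cambridge Univ. Press, 1990.

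\bibitem{LTT} J. S. W. Lamb, G. Tenaglia and D. Turaev, Nonuniform expansion and diffusive noise imply random horseshoes and random Young towers, arXiv:2501.11656.

\bibitem{LY} F. Ledrappier and L.-S. Young, Entropy formula for random transformations, \emph{Probab. Theory Related Fields} 80 (1988).

\bibitem{LS} Z. Liu and Y. Shi, Quantitative exponential mixing for the randomized Chirikov standard map, arXiv:2605.20702.

\bibitem{MT} T. Morimoto and N. Tanaka, The classification of the real primitive infinite Lie algebras, \emph{J. Math. Kyoto Univ.} 10 (1970).

\bibitem{Shn} S. Shnider, The classification of real primitive infinite Lie algebras, \emph{J. Differential Geom.} 4 (1970).

\bibitem{Ten} G. Tenaglia, Abundance of typical horseshoes for the random standard map, arXiv:2609.12908.

\bibitem{Tra} A. Trahtman, The road coloring problem, \emph{Israel J. Math.} 172 (2009).

\end{thebibliography}
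\end{document}
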